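\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bS}{\mathbf S}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
{\LARGE\bf The Generic Finiteness of Minimal Surfaces\\[2mm] in Dimensions Three and Four}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a generic metric on a closed manifold of dimension three or four has only finitely many closed minimal surfaces of bounded genus and area, self-intersections and branch points being allowed.
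\end{abstract}

\section{Introduction and Preliminaries}

The bumpy metric theorems of White \cite{W1,W2} and Moore \cite{Mo1} imply that a generic metric has only countably many closed immersed minimal surfaces (compare \cite{Su}). They do not show that finitely many lie below given bounds on genus and area, because a sequence may converge with multiplicity while necks pinch. Generic finiteness theorems are known for embedded surfaces in three-manifolds \cite{Sh,Ca}, and for discs in the Plateau problem \cite{BT}. To our knowledge the question has remained open for immersed surfaces in dimension three and for surfaces in dimension four. In these dimensions the sheets of a generic minimal surface can cross, so necks can also form between different sheets. We settle both cases. We first introduce the objects that occur in the proof.

\subsection{Closed minimal surfaces}

Let $M$ be a closed smooth manifold of dimension $n=3$ or $4$, and let $\G$ be the space of smooth metrics on $M$ with the $C^\infty$ topology. A property is \emph{generic} if it holds outside a meager subset of $\G$. A \emph{minimal surface} is a nonconstant conformal harmonic map from a closed connected surface, possibly nonorientable. It is a branched cover of a \emph{simple} one, which is injective on a dense open set and is determined by any open piece of its image \cite{GOR}.

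Let $u:\tilde S\to M$ be a disjoint union of finitely many distinct simple minimal surfaces, and put $S=u(\tilde S)$. The tangent planes extend smoothly over the branch points, so the normal bundle $N\to\tilde S$ is smooth. We write the quadratic part of the area as
\begin{equation}\label{I}
I(v)=\frac12\int\big(|\nabla v|^2-\mathcal R(v,v)\big)\,dA .
\end{equation}
The Dirichlet integral is conformally invariant and $\mathcal R\,dA$ is smooth. Hence, in a smooth conformal metric on $\tilde S$, the Jacobi operator $L$ is elliptic and self-adjoint with smooth coefficients.

We call $S$ \emph{regular} if $L$ is invertible and each $p\in S$ has one of the following types.
\begin{itemize}
\item[(I)] The map $u$ is an immersion at all preimages $y_1,\dots,y_m$ of $p$, and the projection $T_pM\to\bigoplus N_{y_j}$ is onto.
\item[(II)] $n=3$, the point $p$ has one preimage, $du$ has a simple zero there, and the Gauss map is an immersion there.
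\end{itemize}
Near a point of type I there are coordinates in which all sheets are linear planes. If $(n,m)=(3,3)$ or $(4,2)$, we call $p$ an \emph{isolated crossing}. At any other point of type I the tangent planes contain a common line.

\subsection{Balanced Jacobi fields}

Let $S$ be regular, and let $\pi:\Sigma\to\tilde S$ be a branched cover by a closed surface, possibly disconnected. Formula \eqref{I} defines $I(\pi,v)$ for $v\in W^{1,2}(\Sigma,\pi^*N)$. Its critical points in $v$ are the Jacobi fields.

A smooth vector field $Y$ on $M$ is \emph{admissible} if it is tangent to every sheet of $S$ and vanishes near the points of type II. Its flow acts on $\tilde S$ and on $N=u^*TM/T\tilde S$, and so on the pairs $(\pi,v)$. The derivative of $I(\pi,v)$ along this flow has the form $\int q_Y(v)\,dA$, where $q_Y$ is a quadratic form in $(v,\nabla v)$. We call a Jacobi field \emph{balanced} if
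\begin{equation}\label{bal}
\int_\Sigma q_Y(v)\,dA=0\qquad\text{for all admissible }Y .
\end{equation}

\subsection{Planar ends}

Let $Q=\{[z]:z\cdot z=0\}\subset\C\mathbb P^{n-1}$. An oriented plane with orthonormal basis $e_1,e_2$ is identified with the null line $[e_1-ie_2]\in Q$. So an unoriented plane has two conjugate null lines.

A complete branched minimal surface of finite total curvature in $\R^n$ has the form $\mathrm{Re}\int\omega$. Here $\omega$ is a $\C^n$-valued meromorphic form on a compact connected Riemann surface, with $\omega\cdot\omega=0$ and imaginary periods. The ends are the poles of $\omega$, and the Gauss map is the class of $\omega$ in $Q$. An end is \emph{planar and parallel to} a plane $P$ if $\omega$ is holomorphic there modulo one of the null lines of $P$. Equivalently, the end stays within bounded distance of $P$; it need not be embedded. The residue at such an end is real and null, hence zero.

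A tuple of planes $(P_1,\dots,P_m)$ is \emph{exceptional} if there is such a surface, with nonconstant Gauss map, each end of which is planar and parallel to some $P_i$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $M$ be a closed manifold of dimension three or four. A generic $g\in\G$ has the following property. For all $\gamma$ and $\Lambda$, the minimal surfaces $\Sigma\to(M,g)$ with $\Sigma$ oriented of genus at most $\gamma$ and with area at most $\Lambda$ have only finitely many distinct images.
\end{theorem}

Nonorientable surfaces are included by passing to the orientation cover. In dimension three neither the genus bound \cite{ChS} nor the area bound \cite{CH} can be dropped. The case $\gamma=0$ gives a generic smooth form of the conjecture of Simon and Lin on analytic targets (see \cite{Ru}).

\begin{corollary}\label{cor}
For generic $g$, the energies of harmonic maps $S^2\to(M,g)$ form a closed discrete set.
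\end{corollary}

The necks at crossings are controlled by the next theorem, which holds in every dimension.

\begin{theorem}\label{flat}
Let $n\ge3$ and $m\ge1$.
\begin{itemize}
\item[(a)] Planes $P_1,\dots,P_m\subset\R^n$ that contain a common line are not exceptional.
\item[(b)] The exceptional $m$-tuples lie in a countable union of submanifolds of positive codimension.
\end{itemize}
\end{theorem}

Theorem \ref{flat} is proved in \S\ref{s-flat}, using the Ax--Schanuel theorem for periods. In \S\ref{s-gen} we show that generically there is no nonzero balanced Jacobi field. In \S\ref{s-neck} we construct one from any infinite sequence of minimal surfaces of bounded genus and area. The non-concentration estimates there follow the strategy of Simon \cite{Si}. The idea of excluding convergence to multiple covers by means of a linear operator on branched covers is that of super-rigidity; see \cite{We}, and \cite{Ba} for minimal surfaces.

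\section{Some basic results}

\subsection{Compactness}

For a branched minimal surface, let $\mu$ be the sum of $|A|^2dA$ and the counting measure of the branch points. We use the standard compactness theorem in the following form (see \cite{CS,W4}, and \cite{CO} for the last assertion).

\begin{theorem}\label{cpt}
There is $\varepsilon_0\in(0,1)$ with the following property. Let $\Sigma_k$ be proper branched minimal surfaces in $(M,g)$, or in rescalings of $(M,g)$ converging to $\R^n$. Suppose that the area ratios and the total masses of $\mu_k$ are bounded. Then a subsequence converges smoothly as immersions outside a finite set. The convergence is smooth on the concentric half of any small ball in which $\mu_k<\varepsilon_0$. The limit extends over the finite set as a finite union of branched minimal surfaces. In $\R^n$ these are complete and of finite total curvature.
\end{theorem}

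\subsection{The Ax--Schanuel theorem}\label{s-AS}

Let $\mathbb V$ be a polarized integral variation of Hodge structure of weight one on a smooth irreducible variety $B$, with fiber $V$ at a base point. Assume that the Zariski closure $G$ of the monodromy is connected, and let $\fg$ be its real Lie algebra. Then $G$ is semisimple and is normal in the generic Mumford--Tate group \cite{D2,An}. In particular, if $J$ is the Hodge complex structure of any fiber, transported to $V_\R$, then
\begin{equation}\label{Jg}
[J,\fg]\subset\fg .
\end{equation}

The \emph{period torsor} $\mathbf T\to B$ consists of the isomorphisms
\[
f=D\circ\tau:\mathbb V_{b,\C}\to V_\C ,
\]
where $\tau$ is parallel transport along a path and $D\in G(\C)$. It is algebraic for the de Rham structure on $\mathbb V_\C$. The function $D$ is defined up to right multiplication by monodromy, and $dD\,D^{-1}$ is an algebraic form. Let $\mathcal L\subset\mathbf T$ be the leaf consisting of all the $\tau$.

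\begin{theorem}[{\cite[Theorem A]{BCFN}, \cite[Theorem 1.3]{BTs}}]\label{AS}
Let $W\subset\mathbf T$ be an irreducible algebraic subvariety. If a component of $W\cap\mathcal L$ has Zariski dense projection to $B$, then its codimension in $W$ is at least $\dim G$.
\end{theorem}

\subsection{Two identities for null forms}

Put $\bS=Q^{2m}$. A \emph{null datum} is a triple $(C,\omega,s)$, where $C$ is a compact connected Riemann surface, $s\in\bS$, and $\omega$ is a $\C^n$-valued meromorphic form such that
\begin{itemize}
\item $\omega\cdot\omega=0$, the Gauss map is nonconstant, and all residues vanish;
\item at each pole, $\omega$ is holomorphic modulo one of the lines $s_1,\dots,s_{2m}$.
\end{itemize}
The periods are not restricted. We write $[\omega]\in H^1(C,\C)^n$ for the class of $\omega$, and $\langle\,,\rangle$ for the cup product.

Fix a real unit vector $e$, and put $H_{ab}=\delta_{ab}-2e_ae_b$. If a null vector $z$ represents the plane $P$, then
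\[
H(z):=\sum H_{ab}z^a\bar z^b=|z|^2\dist(e,P)^2 .
\]
Thus $H\ge0$ on the null cone, with equality exactly over the set $Q_e\subset Q$ of planes containing $e$. This set is a sphere $S^{n-2}$ and is the fixed set of an antiholomorphic involution. So it is a totally real submanifold of maximal dimension. For an $n$-tuple $\Pi$ of cohomology classes put
\[
\mathcal H(\Pi)=i\sum H_{ab}\langle\Pi^a,\overline{\Pi^b}\rangle .
\]

\begin{lemma}\label{pos}
If $s\in Q_e^{2m}$, then $\mathcal H([\omega])>0$.
\end{lemma}

\begin{proof}
At a pole $q$ with coordinate $w$, choose a vector $a_q$ in the given line and a polynomial $f_q$ in $1/w$, without constant term, such that $\omega-a_q\,df_q$ is holomorphic. With cutoff functions $\chi_q$ of disjoint supports, $\omega_0=\omega-\sum a_q\,d(\chi_qf_q)$ is a smooth closed representative of $[\omega]$.

Integrate $i\sum H_{ab}\,\omega^a\wedge\bar\omega^b$ outside the discs $|w|<\delta$. The terms quadratic in $a_q$ vanish, since $H(a_q)=0$. By Stokes' theorem the mixed terms are combinations of the integrals $\oint w^{-j}\bar w^l\,d\bar w$ with $j\ge1$, $l\ge0$, and of their conjugates. These are zero. So the integral tends to $\mathcal H([\omega])$ as $\delta\to0$. The integrand is nonnegative. It is not identically zero, because a nonconstant holomorphic map cannot take values in $Q_e$.
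\end{proof}

\begin{lemma}\label{iso}
In a holomorphic one-parameter family of null data with $s$ and the pole orders fixed, the Gauss--Manin derivative satisfies $\sum_a\langle[\omega^a],\nabla[\omega^a]\rangle=0$.
\end{lemma}

\begin{proof}
Let $X$ be a local primitive of $\omega$. Let $\dot X$ be its derivative along a meromorphic lift of the parameter direction to the family of curves. Then $d\dot X$ is a differential of the second kind representing $\nabla[\omega]$. By the bilinear relations, the sum in question is a multiple of the sum of the residues of $\dot X\cdot\omega$. A change of lift adds a multiple of $\omega$ to $\dot X$, and so does not change $\dot X\cdot\omega$. Hence each residue can be computed in a local coordinate $w$ on the family, and only the poles of $\omega$ contribute.

At a pole write $X=fa+X_0$, with $a$ a fixed null vector, $f$ having a pole of order $d$, and $X_0$ holomorphic. The equation $2\,df\,(a\cdot dX_0)+dX_0\cdot dX_0=0$ gives $a\cdot X_0=c+O(w^{d+2})$, where $c$ depends only on the parameter. Therefore
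\[
\dot X\cdot\omega=\dot f\,(a\cdot dX_0)+(a\cdot\dot X_0)\,df+\dot X_0\cdot dX_0=\dot c\,df+\text{holomorphic terms},
\]
which has no residue.
\end{proof}

\section{Minimal surfaces with planar ends}\label{s-flat}

In this section we prove Theorem \ref{flat}. Tuples of oriented planes form the real locus $\bS_\R=\{s:s_{m+i}=\bar s_i\}$ of $\bS$. A tuple is exceptional exactly when it carries a \emph{real} null datum, that is, one with $s\in\bS_\R$ and $[\omega]$ imaginary.

For such a datum $\mathcal H([\omega])=0$, since $H_{ab}$ is symmetric and the cup product is skew. Together with Lemma \ref{pos} this proves (a). For (b) we complexify a family of real data and continue it to a point over $Q_e^{2m}$.

\subsection{Complexification}

Fix the genus, the pole orders and the assignment of lines to poles; there are countably many choices. All null data with these invariants occur in an algebraic family over a quasi-projective variety $\mathbf D$. The real data form a real analytic subset of $\mathbf D$. This is a countable union of real analytic submanifolds on each of which $s$ has constant rank. It suffices to show that this rank is less than $\dim\bS_\R$.

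Suppose it is not. Then there is a real analytic family $(C_s,\omega_s,s)$ of real data over an open subset of $\bS_\R$. The triples $(\bar C_s,\bar\omega_s,s)$ are also null data, and are parametrized by the complex conjugate variety $\mathbf D'$. The two families together extend to a local holomorphic section of
\[
s:\mathbf D\times_\bS\mathbf D'\to\bS .
\]
Let $Z$ be the image of this section, $Z_\R\subset Z$ the original family, and $B$ the Zariski closure of $Z$. Any holomorphic function vanishing on $Z_\R$ vanishes on $Z$. So we may move the base point within $Z_\R$ into any nonempty Zariski open subset of $B$, and shrink $Z$ accordingly.

A point of $B$ is a pair of null data $(C,\omega,s)$, $(C',\omega',s)$. Put
\[
\mathbb V=H^1(C)\oplus H^1(C'),\qquad \Pi=([\omega],[\omega']),
\]
and polarize $\mathbb V$ by the sum of the cup products. Then $\Pi$ is an algebraic section of $\mathbb V_\C^n$. After shrinking $B$ and passing to a finite \'etale cover we are in the situation of \S\ref{s-AS}. We trivialize $\mathbb V$ over $Z$ by parallel transport.

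At the base point $C'=\bar C$. So the antidiagonal $V_0\subset V_\R$ is a real isotropic subspace. On $Z_\R$ we have $\Pi=iF$ with $F\in V_0^n$. Lift $Z$ to $\hat Z\subset\mathcal L$ by setting $D=1$, and let $W\subset\mathbf T$ be the Zariski closure of $\hat Z$. Since $f\Pi$ is a regular function on $\mathbf T$,
\begin{equation}\label{V0}
f\Pi\in V_{0,\C}^n\qquad\text{on }W .
\end{equation}

\begin{lemma}\label{subm}
After moving the base point, $(D,s):W\to G(\C)\times\bS$ is a submersion there.
\end{lemma}

\begin{proof}
Move the base point to a smooth point of $W$ at which the algebraic form $dD\,D^{-1}$ has its maximal rank $r$. Near this point $\{D=1\}$ is a submanifold of codimension $r$ containing $\hat Z$. By Theorem \ref{AS}, $r=\dim G$. Moreover $\hat Z$ lies in a fiber of $D$ and is a section of $s$.
\end{proof}

We replace $W$ by a smooth affine neighborhood of the base point on which $(D,s)$ is a submersion.

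\subsection{Reduction to a compact group}

Let $U\subset V_\R$ be the subspace annihilated by all noncompact simple ideals of $\fg$. It is $G$-invariant.

\begin{lemma}\label{unit}
We have $f\Pi\in U_\C^n$ on $W$.
\end{lemma}

\begin{proof}
Take a point of $\hat Z$ over $Z_\R$, and let $\xi\in\fg$. By Lemma \ref{subm} there is a holomorphic curve in $W$ through this point along which $s$ is constant and $\dot D=\xi$. The derivative of $f\Pi$ along it is $\nabla\Pi+\xi\Pi$. By \eqref{V0}, $\sum\langle\Pi^a,\nabla\Pi^a+\xi\Pi^a\rangle=0$. Lemma \ref{iso}, applied to $C$ and to $C'$, now gives
\begin{equation}\label{mom}
\sum_a\langle F^a,\xi F^a\rangle=0\qquad\text{for all }\xi\in\fg .
\end{equation}

Let $J$ be the Hodge complex structure at this point, so that $\|v\|^2=\langle v,Jv\rangle$ is positive definite. By \eqref{Jg}, $\fg=\mathfrak k\oplus\fp$, where $\mathfrak k$ commutes and $\fp$ anticommutes with $J$. These are the skew and the symmetric elements of $\fg$, so this is a Cartan decomposition. For $X\in\fp$ we have $JX=\frac12[J,X]\in\fg$, and hence $JX^2=\frac12[JX,X]\in\fg$. Taking $\xi=JX^2$ in \eqref{mom} gives $\sum\|XF^a\|^2=0$.

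So each $F^a$ is annihilated by $\fp+[\fp,\fp]$, which is the sum of the noncompact simple ideals. The assertion thus holds over $Z_\R$, whose lift is Zariski dense in $W$.
\end{proof}

On $U$ the algebra $\fg$ acts by skew maps for the Hodge metric of the base point. Hence $G(\C)$ acts on $U_\C$ through the complexification $K_\C$ of a compact connected group $K\subset O(U)$. The monodromy is real, so it acts through $K$. Put $\Delta=D|_U$ and
\[
\phi=\|\log(\Delta^*\Delta)\| ,
\]
using the Hilbert--Schmidt norm. This is a single-valued continuous function on $W$, and it vanishes exactly where $\Delta\in K$.

\subsection{Continuation to special position}

\begin{lemma}\label{cont}
There is a point of $W$ at which $\phi=0$ and $s\in Q_e^{2m}$.
\end{lemma}

\begin{proof}
Let $d=\dim K$. The function $\|\log(\Delta^*\Delta)\|$ on $K_\C$ is a plurisubharmonic exhaustion, and solves the homogeneous Monge--Amp\`ere equation outside $K$ \cite{GS,LS}. Its Monge--Amp\`ere measure is therefore a positive multiple of Haar measure on $K$. So $T=(dd^c\phi)^d$ is a closed positive current on $W$, supported in $\{\phi=0\}$. If $d=0$, then $\phi=0$ and $T=1$.

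Embed $W$ as a closed subvariety of an affine space with coordinates $w$, and put $\psi_0=-\frac12\log(1+|w|^2)$. The Gauss--Manin connection has regular singularities \cite{D1} and the monodromy on $U$ is unitary. Hence $\Delta^{\pm1}$ grow polynomially, and $\phi\le C(1-\psi_0)$. Choose a smooth projective compactification $\overline W$ to which $s$ and the embedding extend as morphisms, and a K\"ahler form $\Theta$ on it. Then $\psi_0$ and $\phi+C\psi_0$ are quasi-plurisubharmonic on $\overline W$. By \cite[Proposition 1.6 and Theorem 1.8]{BEGZ}, $T$ has finite mass and its extension by zero to $\overline W$ is closed.

Put $T'=T\wedge\Theta^l$, with $l=\dim W-d-\dim\bS$. Then $s_*T'$ is a closed current of degree zero on the connected manifold $\bS$, so it is a constant $c$. We have $c>0$, because $(\Delta,s)$ is a submersion at the base point, where $\Delta=1$.

Choose a convex increasing function $\chi$ with $\chi(0)=0$ and $\chi'\le1$, tending to $-\infty$ at $-\infty$ so slowly that $\psi=\chi(\psi_0)$ is integrable against $T'$. The distribution $\beta=s_*(\psi T')$ satisfies
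\[
dd^c\beta\ge-C\,s_*(\Theta\wedge T').
\]
On a small coordinate ball meeting $Q_e^{2m}$, write the closed positive current $C\,s_*(\Theta\wedge T')$ as $dd^c\beta_1$, with $\beta_1$ plurisubharmonic and bounded above. Then $\beta_2=\beta+\beta_1$ is plurisubharmonic, and $\beta\ge\beta_2-C$.

A totally real submanifold of maximal dimension is not locally pluripolar. So $\beta_2(s_0)>-\infty$ for some $s_0\in Q_e^{2m}$. The averages of $\beta$ over small balls about $s_0$ are then at least some constant $-C_0$. Since $s_*T'=c$, over each such ball there is a point of $W$ with $\phi=0$ and $\psi\ge-C_0/c$. The set $\{\psi\ge-C_0/c\}$ is compact in $W$. A limit of these points lies over $s_0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{flat}(b).}
At the point given by Lemma \ref{cont}, Lemma \ref{pos} yields
\[
\mathcal H(\Pi)=\mathcal H([\omega])+\mathcal H([\omega'])>0 .
\]
On the other hand, parallel transport and $\Delta\in K$ are real and preserve $\langle\,,\rangle$. By Lemma \ref{unit}, $\mathcal H(\Pi)=\mathcal H(f\Pi)$. This is zero by \eqref{V0}, since $V_0$ is real and isotropic. We have reached a contradiction. \hfill$\Box$

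\section{Generic metrics}\label{s-gen}

We use Lemma \ref{sard} of the Appendix. It says that, for a generic metric, every solution of a given Fredholm problem can be continued to first order along every variation of the metric.

\subsection{Regularity}

The next proposition is essentially contained in \cite{Mo1,Mo3,W2,W3}, apart from its last clause and the treatment of branch points when $n=3$. We do not use the absence of branch points in dimension three stated in \cite[Theorem 5.1.1]{Mo2}. The count below leaves room for simple branch points, as does the index formula of \cite{BT}.

\begin{proposition}\label{reg}
For generic $g$, every finite union $S$ of simple minimal surfaces is regular, and the tangent planes at its isolated crossings are not exceptional.
\end{proposition}

\begin{proof}
Fix $\tilde S$, distinct points $y_1,\dots,y_m\in\tilde S$, and integers $k_j\ge0$. The unknowns are a map $u$ in a high H\"older space, a conformal structure in a local slice of the Teichm\"uller space of the marked surface, and a point $p\in M$. We require that $u$ be harmonic and conformal, that $u(y_j)=p$, and that the derivatives of $u$ of orders $1,\dots,k_j$ vanish at $y_j$. The Hopf differential of a harmonic map is holomorphic. So these are an elliptic system and finitely many further equations, and the problem is Fredholm. We apply Lemma \ref{sard} to all of these countably many problems. Let $S$ be given, let $y_j$ be the preimages of $p\in S$, and let $k_j$ be their branching orders.

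In each component choose a small embedded disc that meets no other sheet and no $y_j$. Let $O$ be the union of these discs, and let $f\in C_c^\infty(O,N)$. Vary $g$ by a conformal factor that is supported near $O$, vanishes on $S$, and has a normal derivative proportional to $f$. The first order continuation $\dot u$ has a normal part $v$ satisfying
\begin{equation}\label{jet}
Lv=f,\qquad v=e^\perp+O(|w|^{k_j+1})\ \text{ at }y_j .
\end{equation}
Here $e=\dot p$ is regarded as a constant vector field in coordinates about $p$, and $w$ is a coordinate at $y_j$. Every element of $\ker L$ is orthogonal to all such $f$, so it vanishes by unique continuation. Thus $L$ is invertible.

Let $\mathcal T$ be a distribution supported at the $y_j$, of order at most $k_j$ at $y_j$, which annihilates all the sections $L^{-1}f$. Then $L^{-1}\mathcal T$ vanishes on $O$, and hence away from the $y_j$. By ellipticity it has order at most $k_j-2$ at $y_j$. So the $k_j$-jets of the sections $L^{-1}f$ span a space of dimension at least
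\[
(n-2)\sum_j\Big[\binom{k_j+2}2-\binom{k_j}2\Big]=(n-2)\sum_j(2k_j+1).
\]
By \eqref{jet} all these jets are jets of sections $e^\perp$. Therefore
\begin{equation}\label{count}
(n-2)\sum_j(2k_j+1)\le n .
\end{equation}
If all $k_j=0$, the map $e\mapsto(e^\perp(y_j))$ is onto, and $p$ has type I. Otherwise $n=3$, $m=1$ and $k_1=1$. In that case $e\mapsto j^1e^\perp$ is bijective, which says that the Gauss map is an immersion. So $p$ has type II.

Finally, identify $T_pM$ with $\R^n$ by a local $g$-orthonormal frame. Add to the problem the condition that the tangent planes at an isolated crossing lie in one of the submanifolds of Theorem \ref{flat}(b). By the same duality argument we can choose $f$ with $v(y_j)=0$ and $\nabla v(y_j)$ arbitrary. Then $e=0$, and the planes move with the arbitrary velocities $\nabla v(y_j)$. So no solution of the enlarged problem can be continued along all variations, and generically there is none.
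\end{proof}

\subsection{Absence of balanced Jacobi fields}

\begin{proposition}\label{nobal}
For generic $g$, no branched cover of a regular $S$ carries a nonzero balanced Jacobi field.
\end{proposition}

\begin{proof}
A regular $S_0$ for $g_0$ belongs to a locally unique smooth family $S(g)$ of regular surfaces (\S\ref{s-pers}). Stratify $S(g)$ by the type and the number of sheets. Let $P_0\subset S_0$ be a finite set containing the zero-dimensional strata, and let $\pi_0$ be a cover branched only over $P_0$.

Let $b$ be coordinates for the nearby sets $P(g,b)\subset S(g)$ obtained by moving each point within its stratum. Choose a smooth family of diffeomorphisms $\sigma_{g,b}$ of $\tilde S$ carrying the preimage of $P_0$ to that of $P(g,b)$, together with isomorphisms of the normal bundles over them. We can arrange that they depend on $g$ only through $S(g)$, and that their variation in $b$ is induced by admissible fields. Put
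\[
\mathcal I(g,b,v)=I_g(\sigma_{g,b}\circ\pi_0,v),\qquad v\in W^{1,2}(\pi_0^*N)\setminus\{0\}.
\]
This function is smooth, it is quadratic in $v$, and its Hessian in $(b,v)$ is Fredholm. The triples $(g,S,P)$ form a second countable space, and there are countably many covers branched over a given finite set. Hence there are countably many functions $\mathcal I$ such that every nonzero balanced Jacobi field, for any metric, gives a solution of $d_{b,v}\mathcal I=0$ for one of them.

Consider such a solution. Let $\psi\ge0$ be a function supported near the set $O$ of the previous proof, and positive somewhere on each disc. Take the variation $\dot g=\psi\,\dist(\cdot,S)^2g$. It leaves $S(g)$ unchanged, and
\[
\dot{\mathcal I}=\int\psi|v|^2\,dA>0
\]
by unique continuation. The Hessian of $\mathcal I$ is symmetric and, by homogeneity, has $(0,v)$ in its kernel. But $d\dot{\mathcal I}(0,v)=2\dot{\mathcal I}\ne0$. So $d\dot{\mathcal I}$ is not in the image of the Hessian, and the solution cannot be continued to first order. Now apply Lemma \ref{sard}.
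\end{proof}

\section{Neck estimates}\label{s-neck}

In this section $g$ satisfies the conclusion of Proposition \ref{reg}. We let $\Sigma_k$ be oriented minimal surfaces of bounded genus and area with pairwise distinct images, and we pass to subsequences freely.

\subsection{The limit surface}

The monotonicity formula bounds the area ratios of $\Sigma_k$. The Gauss equation and the Gauss--Bonnet formula bound $\mu_k$. By Theorem \ref{cpt}, $\Sigma_k$ converges smoothly outside a finite set $P$ to a branched cover $\pi:\Sigma\to\tilde S$ of a regular $S$. By monotonicity the images converge to $S$ in the Hausdorff distance. We may assume that $P\subset S$ contains all points of type II.

Over any compact subset of $\Sigma$ lying outside $P$, the surface $\Sigma_k$ is the normal graph of a section $v_k\to0$. For $p\in P$ we specify below neighborhoods $U_p(s)$ of size $s$. Fix a small $r>0$, and let
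\[
\epsilon_k^2=\int\big(|v_k|^2+|\nabla v_k|^2\big),
\]
the integral being over the part of $\Sigma$ outside the sets $U_p(r/2)$. If $\epsilon_k=0$, the image of $\Sigma_k$ is that of a component of $\tilde S$. So $\epsilon_k>0$ for large $k$.

Constants $C$ are independent of $k$ and $r$, while $C_r$ may depend on $r$. The symbol $o(\cdot)$ refers to $k\to\infty$ with $r$ fixed.

We shall twice use the following fact. Remove from a disc of radius $2r$ some small discs near its center whose doubles are disjoint. A function $f$ on the remaining domain extends over the small discs with at most a fixed multiple of its Dirichlet integral. Hence it satisfies the Sobolev inequalities uniformly, and
\begin{equation}\label{poi}
\int f^2\le Cr^2\int|\nabla f|^2+C\int_{\{r\le|x|\le2r\}}f^2 .
\end{equation}
For a multi-valued $v$ we apply this to $f=(\sum|v|^2)^{1/2}$, the sum being over the values.

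\subsection{Estimates at points of type I}

Choose coordinates $X$ about $p$ in which the sheets are linear planes, and let $U(s)=\{|X|<s\}$. Each sheet, with each of its two orientations, lifts to the oriented Grassmann bundle, and these lifts are disjoint. Let $\rho$ be the distance from the tangent plane of $\Sigma_k$ to their union. On a small normal graph, $\rho$ is comparable to $|v|+|\nabla v|$. Put
\begin{equation}\label{E}
E_k=\epsilon_k^2+\int_{\Sigma_k\cap U(r)}\rho^2 .
\end{equation}
Then $E_k\to0$.

\begin{lemma}\label{str1}
There are $\lambda_k=o(E_k^{1/2})$, and on each sheet boundedly many discs of radius $\lambda_k$, tending to $p$ and with disjoint doubles, such that in $U(2r)$ we have $\Sigma_k=\Omega_k\cup Z_k$, where:
\begin{itemize}
\item[(1)] $\Omega_k$ is a multi-valued normal graph $v_k$ over the oriented sheets with these discs removed, it has boundedly many values, and $\sup_{\Omega_k}\rho\to0$;
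\item[(2)] $\Area Z_k\le C\lambda_k^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\ell_k=E_k^{1/2}$. Rescale $\Sigma_k$ by $\ell_k^{-1}$ about any points $x_k\to p$, and consider a component $\mathrm{Re}\int\omega$ of the limit. By \eqref{E}, the distance from its Gauss map to the set of oriented tangent planes of $S$ at $p$ is square integrable. An end has infinite area. So at each end the Gauss map tends to one of these planes, with null line $a$. The component of $\omega$ orthogonal to $a$ is then square integrable, and hence holomorphic. Thus all ends are planar and parallel to sheets of $S$. These planes are not exceptional, by Theorem \ref{flat}(a) or, at an isolated crossing, by Proposition \ref{reg}. So the Gauss map is constant, and $\rho=0$ on the limit.

Call $(x_k)$ a \emph{concentration sequence} if $\mu_k(B(x_k,s_k))\ge\varepsilon_0$ for some $s_k=o(\ell_k)$. Since $\mu_k$ is bounded, there are boundedly many such sequences at mutual distances at least a constant times $\ell_k$. Choose a family $(x_{k,j})$ of them that cannot be enlarged, even along a subsequence.

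Fix $\sigma>0$, and let $x_k\in\Sigma_k$ have distance at least $\sigma\ell_k$ from all $x_{k,j}$. If $x_k\to p$, the rescalings about $x_k$ subconverge smoothly near the origin, so $\rho(x_k)\to0$. If $x_k$ stays away from $p$, the same follows from smooth convergence to $S$. By a diagonal argument, $\rho\to0$ uniformly outside balls of radius $o(\ell_k)$ about the $x_{k,j}$, and these balls contain all branch points.

Project the $x_{k,j}$ to each sheet, and merge projections whose distance is $o(\ell_k)$. If $\lambda_k/\ell_k\to0$ slowly enough, the discs of radius $\lambda_k$ about the merged points contain the projections of the balls and have disjoint doubles. Outside the balls, each point of $\Sigma_k$ is close to the lift of exactly one oriented sheet, and this sheet is locally constant. The projection to that sheet is a proper local diffeomorphism over the complement of the discs. Its degree is bounded by the area. This defines $\Omega_k$.

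The rest, $Z_k$, is a compact minimal surface in a small ball with boundary length $O(\lambda_k)$. The isoperimetric inequality \cite{HS} gives (2).
\end{proof}

\begin{lemma}\label{fv}
If $Y$ is smooth, supported in $U(2r)$ and tangent to the sheets, then
\[
\int_{\Omega_k}q_Y(v_k)=o(E_k).
\]
\end{lemma}

\begin{proof}
Let $\alpha$ be the pullback of the area form of an oriented sheet to its tubular neighborhood. Since the sheet is minimal, the area form of a small graph is
\[
\big(1+\tfrac12(|\nabla v|^2-\mathcal R(v,v))+O(\rho^3)\big)\alpha .
\]
The flow of $Y$ preserves the sheet, and to first order it acts on the $1$-jets of graphs through its action on $N$. Differentiating along the flow gives
\[
\dv_{\Sigma_k}Y\,dA=d(\iota_Y\alpha)+\big(q_Y(v_k)+O(\rho^3)\big)\alpha\qquad\text{on }\Omega_k .
\]
The left side has integral zero over $\Sigma_k$, and $Z_k$ contributes $O(\lambda_k^2)$. The inner boundary of $\Omega_k$ consists of boundedly many closed curves of length $O(\lambda_k)$. The integral of the smooth form $\iota_Y\alpha$ over each is $O(\lambda_k^2)$. Finally $\int_{\Omega_k}\rho^3=o(E_k)$.
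\end{proof}

\begin{lemma}\label{est1}
If $r$ is small, then $E_k\le C_r\epsilon_k^2$. Along a subsequence, $v_k/\epsilon_k$ converges smoothly in $U(2r)\setminus\{p\}$ to a Jacobi field $v\in W^{1,2}$. Moreover $\int q_Y(v)=0$ for all $Y$ as in Lemma \ref{fv}.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function equal to $1$ on the unit ball and supported in the ball of radius $2$. For $s\le r$ take $Y=\chi(X/s)X$. The Dirichlet integral in dimension two is invariant under dilations of the domain and quadratic in the values. So, for small $r$,
\begin{equation}\label{q}
\begin{aligned}
q_Y(v)&\ge\tfrac12|\nabla v|^2-C|v|^2&&\text{on }U(s),\\
|q_Y(v)|&\le C\big(|\nabla v|^2+s^{-1}|v||\nabla v|+|v|^2\big)&&\text{on }U(2s)\setminus U(s).
\end{aligned}
\end{equation}
Take $s=r$. By Lemma \ref{fv} and \eqref{poi},
\[
\int_{\Omega_k\cap U(r)}\big(|v_k|^2+|\nabla v_k|^2\big)\le Cr^2E_k+C_r\epsilon_k^2+o(E_k).
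\]
Since $Z_k$ contributes $o(E_k)$ to \eqref{E}, we get $E_k\le C_r\epsilon_k^2$ for small $r$. Elliptic estimates give the limit $v$. It has finite energy, so it extends smoothly over the punctures of $\Sigma$.

It remains to exclude concentration at $p$. The Sobolev inequality bounds $v_k/\epsilon_k$ in $L^4(\Omega_k)$. So $\int_{\Omega_k\cap U(s)}|v_k|^2\le C_rs\,\epsilon_k^2$. Lemma \ref{fv} and \eqref{q} then give
\[
\limsup_k\epsilon_k^{-2}\int_{\Omega_k\cap U(s)}|\nabla v_k|^2
\le C_rs+C\int_{U(2s)\setminus U(s)}\big(|\nabla v|^2+s^{-1}|v||\nabla v|\big).
\]
The right side tends to zero with $s$, because $v$ is bounded and has finite energy. Hence we can pass to the limit in Lemma \ref{fv}.
\end{proof}

\subsection{Estimates at points of type II}

Foliate a neighborhood of $p$ by minimal discs $\{h=\text{const}\}$, with the leaf $h=0$ tangent to $S$ at $p$. Choose coordinates $x=x_1+ix_2$ that are constant along the orthogonal trajectories. The flow along these trajectories preserves the area of the leaves, so we may take their area form to be $dx_1dx_2$. We also make the metric Euclidean at $p$. A graph with gradient $q$ then has area density $1+a$, where
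\[
a(x,h,q)=\sqrt{1+\gamma^{ij}(x,h)q_iq_j}-1,\qquad\gamma^{ij}(0)=\delta^{ij},
\]
and $\gamma^{ij}$ is smooth. Put $R=|x|$, and let $U(s)$ be the cylinder $R<s$ in this neighborhood.

In a conformal parameter $w$, the Taylor polynomial of $u$ of degree three is harmonic. So $x=w^2+O(|w|^3)$ and $h=\mathrm{Re}(cw^3)+O(|w|^4)$, and $c\ne0$ because the Gauss map is an immersion. Thus $S$ is the graph of the two-valued function
\begin{equation}\label{hpm}
h_\pm=\pm\mathrm{Re}(cx^{3/2})+O_*(R^2).
\end{equation}
Here $O_*(R^t)$ means that the derivatives of order $j$ are $O(R^{t-j})$.

Now let $\rho$ be the distance from the unoriented tangent plane of $\Sigma_k$ to the nearer of the planes of slopes $\nabla h_\pm(x)$. Define $E_k$ by \eqref{E}. The proof of Lemma \ref{str1} applies, with the single plane $T_pS$. It gives boundedly many discs in the $x$-plane, tending to $0$ and of radius $\lambda_k=o(E_k^{1/2})$, over which $\Sigma_k$ has area $O(\lambda_k^2)$. Over their complement $\mathcal D_k$, the surface is the graph of a $\theta$-valued function $h$ with $|\nabla h|\le C\sqrt r$ and $|h|\le Cr$. We may take $\theta$ independent of $k$. On $\mathcal D_k$ we may replace $\rho$ by the comparable quantity $\min_\pm|\nabla h-\nabla h_\pm|$.

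Let $Y=(\xi(x),\eta(x,h))$ be a $C^1$ field supported over $R<2r$. The first variation of the area density along $Y$ is $\dv\xi+F$, where
\begin{equation}\label{F}
F=a\dv\xi+\xi\cdot a_x+\eta a_h+a_{q_i}\big(\eta_{x_i}+\eta_hq_i-q_j\p_i\xi^j\big).
\end{equation}
Since $\int\dv\xi=0$ over the whole plane, the minimality of $\Sigma_k$ gives
\begin{equation}\label{fv2}
\Big|\int_{\mathcal D_k}\sum F(x,h,\nabla h)\,dx\Big|\le C\|Y\|_{C^1}\lambda_k^2 ,
\end{equation}
where the sum is over the values of $h$.

The two sheets of $S$ make an angle of order $R^{1/2}$, so we need a finer decomposition. Define $\ell(x)>0$ and $\alpha(x)>0$ by
\[
\alpha^2=R+\ell,\qquad\alpha^2\ell^2=E_k .
\]
The function $\ell$ is $\frac12$-Lipschitz and $\ell\le E_k^{1/3}$. By \emph{centers} we mean the origin and the centers of the discs above.

\begin{lemma}\label{str2}
Let $\sigma>0$, and suppose that $x_k$ has distance at least $\sigma\ell(x_k)$ from all centers. Then $\rho=o(|x_k|^{1/2})$ at all points of $\Sigma_k$ over $x_k$.
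\end{lemma}

\begin{proof}
We may assume $x_k\to0$. Write $\ell$ and $\alpha$ for their values at $x_k$, and put
\[
z=(x-x_k)/\ell,\qquad f_k=(h_{x_1}-ih_{x_2})/\alpha .
\]
By \eqref{hpm}, the same expression for $h_\pm$ converges to $\pm f_0$, where $f_0^2=c_0+c_1z$ and $(c_0,c_1)\neq(0,0)$. The discs shrink to points in the variable $z$, and $f_k$ is locally bounded in $L^2$. By interior estimates, $f_k$ converges smoothly to a holomorphic function $f$ on a $\theta$-sheeted cover of $\C$ minus finitely many points. The form $\mathrm{Re}(f\,dz)$ is exact, and
\begin{equation}\label{L2}
\int\min_\pm|f\mp f_0|^2<\infty .
\end{equation}
We show that $f=\pm f_0$. Since $\alpha^2\le(1+\sigma^{-1})|x_k|$, this proves the lemma.

Compactify the cover. By \eqref{L2}, $f\,dz$ is holomorphic at the finite punctures. The mean value inequality on discs of radius $|z|/2$, together with \eqref{L2}, gives $f^2-f_0^2=o(|f_0|/|z|)$ at infinity. So at each puncture over infinity, $(f\mp f_0)\,dz$ is holomorphic for one choice of sign.

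Write $\tr$ for the sum over the sheets. The function $\tr f^2$ is locally integrable, so it has at most simple poles. Apply \eqref{fv2} with $\eta=0$ and with $\xi$ a compactly supported function of $z$, constant near each puncture, and divide by $\alpha^2\ell$. The right side is $O(\lambda_k^2/E_k)$, and the term $\xi\cdot a_x$ contributes $O(\ell)$. In the limit $\mathrm{Re}\int\tr f^2\,\p_{\bar z}\xi=0$. So all residues vanish, and the behavior at infinity gives
\begin{equation}\label{tr}
\tr f^2=\theta f_0^2 .
\end{equation}

Let $z_0$ be the zero of $f_0$, or $z_0=0$ if $f_0$ is constant. At a puncture over infinity write $z-z_0=\zeta^{-d}$. There the single-valued harmonic function $\mathrm{Re}\int f\,dz$ is a sum $h_0+h_1$, where $h_0=\pm\mathrm{Re}\int f_0\,dz=\mathrm{Re}(c'\zeta^{-j})$ and $h_1$ is harmonic at $\zeta=0$. On a circle $|\zeta|=\text{const}$ we have $\oint(h_0*dh_1+h_1*dh_0)=0$, as one checks on Fourier modes. Green's formula therefore gives
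\[
\lim_{t\to\infty}\int_{|z-z_0|<t}\big(\tr|f|^2-\theta|f_0|^2\big)=0 .
\]
By \eqref{tr} the integrand is nonnegative, so it vanishes. Hence $f^2/f_0^2$ is real on every sheet. It is then locally constant, and equal to $1$ by its behavior at infinity.
\end{proof}

\begin{lemma}\label{est2}
If $r$ is small, then $E_k\le C_r\epsilon_k^2$. Along a subsequence, $v_k/\epsilon_k$ converges smoothly in $U(2r)\setminus\{p\}$ to a Jacobi field $v\in W^{1,2}$.
\end{lemma}

\begin{proof}
Merge centers whose distance is $o(\ell)$, keeping the origin as one of the resulting points $x_j$. Put $\alpha_j=\alpha(x_j)$. Let $D_j$ be the disc about $x_j$ of radius $r_j=\sigma_k\ell(x_j)$, where $\sigma_k\to0$ slowly. These discs contain the earlier ones, have disjoint doubles, and satisfy
\begin{equation}\label{small}
\alpha_j^2r_j^2=o(E_k).
\end{equation}
By Lemma \ref{str2}, $\rho=o(R^{1/2})$ uniformly on the complement $\mathcal D_k'$ of the $D_j$. Since $|\nabla h_+-\nabla h_-|$ is comparable to $R^{1/2}$, each value of $h$ over $\mathcal D'_k$ is assigned continuously to a sheet of $S$. Write $h=h_\pm+\hat v$ accordingly, so that $|\nabla\hat v|=\rho$.

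Put $\bar h=\frac12(h_++h_-)$ and $\delta=\frac12(h_+-h_-)$, and define
\[
\xi=x+\frac{(\frac32\delta-x\cdot\nabla\delta)\nabla\delta}{|\nabla\delta|^2}=x+O_*(R^{3/2}),\qquad
\eta=\tfrac32(h-\bar h)+\xi\cdot\nabla\bar h=\tfrac32h+O_*(R^2).
\]
These do not depend on the sign of $\delta$. We have $\xi\cdot\nabla\delta=\frac32\delta$, so $(\xi,\eta)$ is tangent to both sheets. Multiply it by $\chi(x/r)$, and use the resulting field in \eqref{fv2}. On $R\le r$, for small $r$, formula \eqref{F} has leading part $\frac32|q|^2$ and gives
\begin{equation}\label{Fb}
\begin{gathered}
F\ge|q|^2-CR^2,\qquad F_{qq}\ge2,\\
|F_q|+|F_{hq}|\le C(|q|+R),\qquad|F|+|F_h|+|F_{hh}|\le C(|q|+R)^2 .
\end{gathered}
\end{equation}
In particular $F\ge\frac12\rho^2-C\alpha_j^2$ over $D_j\cap\mathcal D_k$.

Over $\mathcal D_k'$ we expand $F$ about the assigned sheet. A superscript $0$ denotes evaluation on that sheet. The field is tangent to the sheet, so $F^0=\dv(a^0\xi)$. The sheet remains critical for the area pulled back by the flow, so $F^0_h=\dv F^0_q$. Hence
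\[
F=\dv\big(a^0\xi+\hat vF^0_q\big)+F^{(2)} .
\]
By \eqref{Fb}, $F^{(2)}\ge\frac12|\nabla\hat v|^2-C\hat v^2$ on $R\le r$. The integral of $|F^{(2)}|$ over $r\le R\le2r$ is at most $C_r\epsilon_k^2$.

Consider a boundary curve $\Gamma$ of the graph over $\p D_j$. It covers, with bounded degree, the boundary of a disc in $\tilde S$ lying over $D_j$. On that disc $|F^0|+|F^0_h|\le C\alpha_j^2$. By the divergence theorem, the fluxes of $a^0\xi$ and of $F_q^0$ through $\Gamma$ are $O(\alpha_j^2r_j^2)$. On $\Gamma$ the function $\hat v$ is bounded, its oscillation is $O(\alpha_jr_j)$, and $|F_q^0|\le C\alpha_j$. So the flux of $\hat vF^0_q$ is also $O(\alpha_j^2r_j^2)$.

Combining these estimates with \eqref{fv2}, \eqref{small} and \eqref{poi}, we obtain
\[
E_k\le C\int_{\mathcal D_k'}\sum\hat v^2+C_r\epsilon_k^2+o(E_k)\le Cr^2E_k+C_r\epsilon_k^2+o(E_k).
\]
For small $r$ this gives $E_k\le C_r\epsilon_k^2$. So $\hat v/\epsilon_k$ converges away from $p$ to a function of finite energy. The limit $v$ of $v_k/\epsilon_k$ is this function times the normal component of $\p_h$ along $S$. By \eqref{hpm} that component has bounded gradient. Hence $v$ has finite energy.
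\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $g$ satisfy the conclusions of Propositions \ref{reg} and \ref{nobal}. Suppose that there is a sequence $\Sigma_k$ as above. Choose $r$ so that Lemmas \ref{est1} and \ref{est2} hold at all points of $P$. Then $v_k/\epsilon_k$ converges, smoothly outside $P$, to a Jacobi field $v\in W^{1,2}(\Sigma,\pi^*N)$. The region defining $\epsilon_k$ is a compact set outside $P$, so $v\ne0$.

By a partition of unity, it suffices to check \eqref{bal} for admissible fields supported near a point of type I. For a point of $P$ this is Lemma \ref{est1}. For any other point it follows from smooth convergence and the proof of Lemma \ref{fv}, with no discs removed. So $v$ is balanced, contrary to Proposition \ref{nobal}. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
A harmonic sphere is conformal. Its energy is a positive integer multiple of the area of the simple surface it covers. By Theorem \ref{main}, only finitely many of these surfaces occur below a given energy. \hfill$\Box$

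\section{Extension}

The assumption $n\le4$ was made only to fix the list of local types. For $n\ge5$, inequality \eqref{count} forces $m=1$ and $k_1=0$. Every point then has type I with one sheet, and the same proof applies without Theorem \ref{flat}(b) and Lemmas \ref{str2} and \ref{est2}. So Theorem \ref{main} and Corollary \ref{cor} hold for all $n\ge3$.

\section{Appendix}

\subsection{A Sard lemma}

Let $\mathcal E(g,x)$ be a map from an open subset of $\G\times\mathcal X$ to a Banach space, where $\mathcal X$ is a separable Banach space. Assume that $\mathcal E$ is smooth in $x$ and along lines in $\G$, that all these derivatives are jointly continuous, and that $D_x\mathcal E$ is Fredholm at each zero. Call a zero \emph{obstructed} if $D_g\mathcal E(\dot g)\notin\mathrm{im}\,D_x\mathcal E$ for some $\dot g$. The following is a variant of the Sard--Smale theorem.

\begin{lemma}\label{sard}
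The metrics that admit an obstructed zero form a meager set.
\end{lemma}

\begin{proof}
Consider an obstructed zero with $\dim\ker D_x\mathcal E=d$. Lyapunov--Schmidt reduction replaces the equation nearby by a finite system $\Phi(g,y)=0$, with $y$ in a ball of $\R^d$. The nearby zeros with kernel of dimension $d$ satisfy $\p_y\Phi=0$. Some component $\Phi_1$ has nonzero derivative in the direction $\dot g$ throughout a neighborhood.

The set of $g$ for which $\Phi_1=\p_y\Phi_1=0$ at some point of a smaller closed ball is locally closed. It meets each line $g+t\dot g$ in critical values of the function $t$ on the smooth hypersurface $\{\Phi_1=0\}$. By Sard's theorem it is nowhere dense. For each $d$, countably many such neighborhoods cover the obstructed zeros with kernel of dimension $d$.
\end{proof}

\subsection{Persistence of regular surfaces}\label{s-pers}

If a regular $S$ has no point of type II, the implicit function theorem for normal graphs gives the family $S(g)$.

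Let $n=3$. The tangent planes define a Legendrian immersion of $\tilde S$ into the contact manifold $\mathbb PT^*M$, also at points of type II. Nearby Legendrian immersions are parametrized by the $1$-jets of small sections of $N$. Let $\nu$ be a local unit normal, and consider the $2$-form $\Psi=\langle\nu,dX\times\nabla\nu\rangle$. On the lift of an immersed surface, $\Psi$ is a constant multiple of the mean curvature times the area form. So $\Psi=0$ is a second order equation for the section, and its linearization is a constant multiple of $L$. This is clear at immersed points and holds everywhere by continuity. The implicit function theorem gives a unique nearby solution, smooth in $g$.

Identify $\nu^\perp$ with $\C$. The Legendrian condition and $\Psi=0$ together say that $\overline{\nabla\nu}\wedge dX=0$. They define a conformal structure on the solution in which the projection to $M$ is weakly conformal and harmonic. The simple zero of $dX$ persists, and so does \eqref{hpm}. Hence $S(g)$ is again regular.

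\end{document}
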